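\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{\bf Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\pd}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Ae}{A^{\rm e}}
\newcommand{\Ag}{A^{\rm g}}
\newcommand{\ug}{u^{\rm g}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[The sharp exponent for magnetic scattering states]
{The sharp Lebesgue exponent for the absolutely continuous spectrum of magnetic Schr\"odinger operators}
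\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider Schr\"odinger operators in $\R^n$, $n\ge2$, with a magnetic field in $L^p$, and show that the survival of scattering states is decided by the exponent $p=2n/3$. Below this exponent, and also at it if $n=2,3$, the absolutely continuous part of the operator is unitarily equivalent to the free Laplacian. Above it, a generic field gives purely singular continuous spectrum, and no state has square integrable local decay. In particular, in dimension three the fields of finite energy are exactly the borderline class.
\end{abstract}

\maketitle

\section{\bf Introduction}

A state can leave bounded regions at a square integrable rate only if it is absolutely continuous. Every dispersive estimate for a magnetic Schr\"odinger operator
\[
H=(i\nabla+A)^2,\qquad B=dA,
\]
therefore rests on information about its absolutely continuous spectrum. For well localized fields a great deal is known. Grillo and Kova\v r\'{\i}k \cite{gk} found that an Aharonov-Bohm field of flux $\alpha$ speeds up the local decay of $e^{-itH}$ in the plane to $t^{-1-{\rm dist}(\alpha,\Z)}$, and asked what happens for general fields. Regular planar fields with fast power decay were treated in \cite{ko}. For dimension three see \cite{kk,bk}.

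For slowly decaying fields the first question is whether anything disperses at all. The classical answers are given in terms of pointwise decay. If $|B(x)|\le C|x|^{-1-\delta}$, then the positive spectrum is purely absolutely continuous \cite{is}. Positive eigenvalues are excluded in \cite{ahk} when $|x|B(x)$ vanishes at infinity in a local average sense. On the other hand, the radial planar fields of Miller and Simon \cite{ms}, which behave like $|x|^{-\gamma}$ with $0<\gamma<1$, produce dense point spectrum. These results say nothing about a field of which one knows only that its energy $\int|B|^2$ is finite. In the Lebesgue scale they suggest the threshold $p=n$.

The corresponding question for electric potentials on the line has a well known answer. The absolutely continuous spectrum survives for every $V\in L^2$ \cite{dk}, and it can disappear for $V\in L^p$ with $p>2$ \cite{pe}. Simon \cite{s4} conjectured that in higher dimensions it survives whenever $\int V^2(1+|x|)^{1-n}dx<\infty$. Positive results under further hypotheses can be found in \cite{de,lns,dku}, but Becker and Yang \cite{by} have recently disproved the conjecture by constructing potentials with pure point spectrum.

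\smallskip

In this paper we determine the threshold for magnetic fields in every dimension. It is not $n$, but
\begin{equation}\label{pc}
p=\frac{2n}{3}.
\end{equation}
For smaller $p$, and for $p=2n/3$ if $n=2,3$, every field in $L^p$ preserves the absolutely continuous spectrum with its full multiplicity, see Theorem \ref{thm-1}. No smallness, symmetry, smoothness or pointwise decay is assumed, and in the plane the total flux may be infinite. For larger $p$ a generic field in $L^p$ leaves no absolutely continuous spectrum, see Theorem \ref{thm-2}. Thus every field of finite energy in $\R^3$ has scattering states at almost all positive energies, while a generic field of finite energy in $\R^2$ has none. To our knowledge both halves of the result are new.

The exponent \eqref{pc} comes from diffraction. A wave which has travelled a distance $L$ can be resolved on the transversal scale $\sqrt L$. To confine it on this scale one needs a field of size $L^{-3/2}$, and such a field in a shell of volume $L^n$ has $L^p$-norm $L^{n/p-3/2}$. We show that a field of this size can split an outgoing spherical wave into thin beams, which can then be turned around at little extra cost. The result is an almost perfect mirror, which works on a whole interval of energies and has arbitrarily small $L^p$-norm if $p>2n/3$.

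The results are stated in section \ref{sec-results}, where we also comment on the origin of the methods. Sections \ref{sec-res} and \ref{sec-mirror} contain the two main ingredients, and the proofs are completed in section \ref{sec-proofs}.

\section{\bf Preliminaries}

\noindent For a real one-form $A\in L^2_{\rm loc}(\R^n)$ we put $D=\nabla-iA$. We denote by $H_A$ the non-negative operator in $L^2(\R^n)$ associated with the form $\|Du\|^2$ on $\{u\in L^2: Du\in L^2\}$. We will use the following standard facts \cite{s1,le}. Two potentials with the same field give unitarily equivalent operators. If $A_j\to A$ in $L^2_{\rm loc}$, then $H_{A_j}\to H_A$ in the strong resolvent sense. Finally, the diamagnetic inequalities hold:
\begin{equation}\label{dia}
|e^{-tH_A}f|\le e^{t\Delta}|f|,\qquad |(H_A+1)^{-1}f|\le(-\Delta+1)^{-1}|f|.
\end{equation}

For $\frac{2n}{n+2}<p<\infty$ let $X_p$ be the Banach space of real closed two-forms $B=(B_{jl})$ with coefficients in $L^p(\R^n)$. The lower bound on $p$ guarantees a potential in $L^2_{\rm loc}$, which we fix as follows. Let $\varphi$ be a smooth radial function of integral one supported in the unit ball. Let $K=\nabla\Delta^{-1}(\delta_0-\varphi)$. By Newton's theorem $K$ is supported in the unit ball, and $|K|\le C|x|^{1-n}$. We set
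\[
B'=\varphi*B,\qquad A'_l(x)=\sum_j\int_0^1 t\,x_jB'_{jl}(tx)\,dt,\qquad A''_l=\sum_jK_j*B_{jl}.
\]
Since $dB=0$, we have $dA'=B'$ and $dA''=B-B'$. Moreover $x\cdot A'=0$, and by Young's inequality
\begin{equation}\label{young}
B'\in C^\infty\cap L^p\cap L^\infty,\qquad A''\in L^p\cap L^{\max(p,2)}.
\end{equation}
We write $A(B)=A'+A''$ and $H(B)=H_{A(B)}$. The map $B\mapsto A(B)$ is linear and continuous from $L^p_{\rm loc}$ to $L^2_{\rm loc}$. The restriction of $A(B)$ to $\{|x|<R\}$ depends only on the restriction of $B$ to $\{|x|<R+1\}$.

\begin{remark}\label{rem-basic}
The operators $H(B(\cdot+y))$ are unitarily equivalent to $H(B)$, and they converge to $-\Delta$ in the strong resolvent sense as $|y|\to\infty$. Hence $\sigma(H(B))=[0,\infty)$ for all $B\in X_p$.

The fields $dA$ with $A\in C_0^\infty$ are dense in $X_p$. Indeed, smooth Fourier multipliers approximate $B$ by closed forms whose Fourier transform is supported in a compact subset of $\R^n\setminus\{0\}$. Such a form has a smooth potential in $L^p$, which can be cut off.
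\end{remark}

\subsection{Notation}
We put $m=n-1$ and write $x=r\omega$, with $r=|x|$ and $\omega$ in the unit sphere $\Sp$, so that $dx=r^m\,dr\,d\omega$. We set $D_r=\omega\cdot D$ and $\T=\R/\Z$. Scalar products are linear in the second argument. The indicator function of a set $\Omega$ is $\one_\Omega$.

\section{\bf Main results}\label{sec-results}

\subsection{Persistence of the absolutely continuous spectrum}

\begin{theorem}\label{thm-1}
Let $\frac{2n}{n+2}<p\le\frac{2n}{3}$, with $p<\frac{2n}3$ if $n\ge4$. Then for every $B\in X_p$ the absolutely continuous part of $H(B)$ is unitarily equivalent to $-\Delta$. In other words, it has infinite multiplicity at almost every positive energy.
\end{theorem}

\subsection{Loss of the absolutely continuous spectrum}
Let $X_*$ be the closure of $\{dA: A\in C_0^\infty\}$ in the Fr\'echet space
\[
C^\infty(\R^n)\cap\bigcap_{2n/3<p\le\infty}L^p(\R^n).
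\]
Its elements are smooth fields which tend to zero at infinity.

\begin{theorem}\label{thm-2}
Let $X=X_p$ with $\frac{2n}{3}<p<\infty$, or let $X=X_*$. Then for all $B$ in a dense $G_\delta$ subset of $X$ the spectrum $[0,\infty)$ of $H(B)$ is purely singular continuous.
\end{theorem}

\noindent Thus for $n=2$ and $n=3$ all fields in $X_p$ have absolutely continuous spectrum if and only if $p\le4/3$ and $p\le2$, respectively. For the time decay we obtain

\begin{corollary}\label{cor}
Let $H=H(B)$.

{\rm (i)} If $B$ is as in Theorem \ref{thm-1}, then for all $u$ in a dense subset of the absolutely continuous subspace, which is infinite dimensional, and for all bounded $\Omega\subset\R^n$,
\[
\int_\R\|\one_\Omega\, e^{-itH}u\|^2\,dt<\infty.
\]

{\rm (ii)} If $B$ is as in Theorem \ref{thm-2}, then for every bounded weight $W>0$ and every $u\ne0$,
\[
\int_\R\|We^{-itH}u\|^2\,dt=\infty.
\]
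In particular, $\|We^{-itH}\chi(H)W\|=\mathcal O(t^{-\beta})$ fails for every $\beta>1/2$ and every real $\chi\in C_0^\infty(0,\infty)\setminus\{0\}$.
\end{corollary}

\begin{remark}
Let $V\in L^1\cap L^\infty$ be real. By \eqref{dia} the operators $|V|^{1/2}e^{-H}$ and $|V|^{1/2}e^{-(H+V)}$ are Hilbert-Schmidt. Birman's theorem \cite[Thm.~XI.10]{rs} then shows that $H$ and $H+V$ have unitarily equivalent absolutely continuous parts. So Theorem \ref{thm-1}, and the absence of absolutely continuous spectrum in Theorem \ref{thm-2}, also hold for $H(B)+V$.
\end{remark}

\begin{remark}
The proof of Theorem \ref{thm-1} follows the idea of Denisov \cite{de} and Denisov and Kupin \cite{dku}, by which the spectral density is controlled through the far field of the Green function at one complex energy. What we add is a lower bound on this far field under gauge invariant $L^p$ hypotheses.

That distant barriers destroy absolutely continuous spectrum goes back to \cite{pe,ss}, and the Baire argument is that of Simon \cite{s3}. Gaussian beams are classical, see \cite{ra}. The closest result to Theorem \ref{thm-2} known to us is the electric counterexample \cite{by}, which we do not use. The new ingredient here is the mirror of Proposition \ref{prop-mirror}. It has to reach the exact exponent, and to cope with the fact that a magnetic waveguide guides in one direction only.
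\end{remark}

\begin{remark}
We do not decide the case $p=2n/3$ for $n\ge4$. Also, Theorem \ref{thm-1} does not exclude additional singular spectrum.
\end{remark}

\section{\bf Resolvent estimates}\label{sec-res}

\subsection{An upper bound at complex energies}
Let $A\in L^2_{\rm loc}$ and $H=H_A$. For $k=k_1+ik_2$ with $k_2>0$, and for compactly supported $f\in L^2$, put
\[
u=(H-k^2)^{-1}f,\qquad Q_k(f)=\re\big(i\bar k\,\langle u,e^{2k_2r}f\rangle\big).
\]

\begin{lemma}\label{lem-agmon}
If $\rho\ge1/k_2$ and $\supp f\subset\{r\le\rho\}$, then
\begin{equation}\label{agmon}
\frac1\rho\int_{\rho<r<2\rho}e^{2k_2r}|u|^2\,dx\le\frac{e^2}{|k|^2}\,Q_k(f).
\end{equation}
For $k=i$ we also have $\|D(e^ru)\|^2\le Q_i(f)$.
\end{lemma}

\begin{proof}
Let $\varphi(r)$ be real, bounded and Lipschitz, and let $w=e^\varphi u$. Testing the equation with $e^{2\varphi}u$ gives
\[
\langle u,e^{2\varphi}f\rangle=\|Dw\|^2-\|\varphi'w\|^2-k^2\|w\|^2+2i\int\varphi'\,\im(\bar wD_rw)\,dx.
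\]
We multiply by $i\bar k=k_2+ik_1$, take the real part and complete the square:
\[
\re\big(i\bar k\langle u,e^{2\varphi}f\rangle\big)=k_2\Big\|\Big(D-i\frac{k_1\varphi'}{k_2}\,\omega\Big)w\Big\|^2+\frac{|k|^2}{k_2}\int(k_2^2-\varphi'^2)|w|^2\,dx.
\]
Now take $\varphi=k_2r$ on $(0,\rho)$, $\varphi'=k_2-1/\rho$ on $(\rho,2\rho)$, and $\varphi'=0$ beyond. Both terms on the right are non-negative. On $(\rho,2\rho)$ we have $k_2^2-\varphi'^2\ge k_2/\rho$ and $\varphi\ge k_2r-1$, which gives \eqref{agmon}. For the last claim keep the first term and let $\rho\to\infty$.
\end{proof}

\subsection{A lower bound at a negative energy}
For the rest of this section $B$ is as in Theorem \ref{thm-1} and $A=A(B)$. We first find a function which is almost covariantly constant at infinity.

\begin{lemma}\label{lem-q}
There is a locally Lipschitz function $q$ on $\{r>1\}$ such that $|q|\le1$ and
\[
\int_1^\infty\!\!\int_\Sp\big(|Dq|^2+|D_rq|\big)\,d\omega\,dr<\infty,\qquad \lim_{r\to\infty}\int_\Sp|1-q|\,d\omega=0.
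\]
\end{lemma}

\begin{proof}
By \eqref{young}, H\"older's inequality and $p<n$ we have
\[
\int_{r>1}(|A''|^2+|A''|)\,r^{-m}\,dx<\infty.
\]
Since $|q|\le1$, we may therefore replace $A$ by $A'$. Then $D_r=\pd_r$.

Let $n\ge3$. As $|A'(r\omega)|\le r^{-1}\int_0^rs|B'(s\omega)|\,ds$, Hardy's inequality gives
\begin{equation}\label{hardy}
\iint|A'|^2\,d\omega\,dr\le4\int|B'|^2\,r^{3-n}\,dx.
\end{equation}
The right hand side is finite. For $p\le2$ this holds because $B'\in L^2\cap L^\infty$. For $2<p<2n/3$ it follows from H\"older's inequality, since $r^{3-n}\in L^{p/(p-2)}(\{r>1\})$. So we can take $q=1$.

Let $n=2$. Then $B'$ is a function in $L^{4/3}\cap L^2$. Write $B'=b_1+b_2$, where $b_1$ is the restriction of $B'$ to $\{|B'|\le r^{-3/2}\}$. Then
\begin{equation}\label{split}
\int\big(r\,b_1^2+r^{-1/2}|b_2|\big)\,dx\le\int|B'|^{4/3}\,dx.
\end{equation}
In polar coordinates $A'=(a_1+a_2)\,d\theta$, with $a_j(r,\theta)=\int_0^rb_j(s,\theta)\,s\,ds$. As in \eqref{hardy}, the first term of \eqref{split} gives $\iint r^{-2}a_1^2\,d\theta\,dr<\infty$.

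To handle $a_2$ we mollify the function $1$ covariantly on the angular scale $r^{-1/2}$. Take $0\le\eta\in C_0^\infty(-1,1)$ with integral one, let $\eta_r(t)=\sqrt r\,\eta(\sqrt r\,t)$, and put
\[
q(r,\theta)=\int_\R\eta_r(\theta-\theta')\exp\Big(i\int_{\theta'}^\theta a_2(r,t)\,dt\Big)\,d\theta'.
\]
Then $|q|\le1$. Let
\[
F=\int_{|t|<r^{-1/2}}|a_2(r,\theta+t)|\,dt,\qquad F_1=\int_{|t|<r^{-1/2}}r\,|b_2(r,\theta+t)|\,dt.
\]
The functions $\eta_r'$ and $\pd_r\eta_r$ have integral zero. Hence we can subtract $1$ from the exponential whenever a derivative falls on $\eta_r$, and we find
\[
|1-q|\le F,\qquad|(\pd_\theta-ia_2)q|\le C\sqrt r\,\min(1,F),\qquad|\pd_rq|\le\frac Cr\min(1,F)+F_1.
\]
It follows that
\[
|Dq|^2+|\pd_rq|\le C\big(F/r+F_1+F_1^2+r^{-2}a_1^2\big).
\]
By \eqref{split} and dominated convergence, $\int F\,d\theta\le2r^{-1/2}\int_{|x|<r}|b_2|\,dx\to0$. Finally, Fubini's theorem and the Cauchy-Schwarz inequality give
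\[
\iint(F/r+F_1)\,d\theta\,dr\le6\int r^{-1/2}|b_2|\,dx,\qquad\iint F_1^2\,d\theta\,dr\le4\int b_2^2\,dx.
\]
Both bounds are finite.
\end{proof}

Fix $M\ge1$ and orthonormal functions $g_1,\dots,g_M\in C^\infty(\Sp)$. For $R\ge4$, $\rho\ge2R$ and $\im k>0$ define
\begin{align}
f_j&=\one_{\{R<r<R+1\}}\,e^{-r}r^{-m/2}g_j(\omega),\qquad u_j(k)=(H-k^2)^{-1}f_j,\nonumber\\
a^\rho_{lj}(k)&=\frac2\rho\int_\rho^{2\rho}\!\!\int_\Sp\overline{q\,g_l}\;r^{m/2}e^{-ikr}u_j(k)\,d\omega\,dr.\label{amp}
\end{align}

\begin{lemma}\label{lem-lower}
As $R\to\infty$, $a^\rho_{lj}(i)\to\delta_{lj}$ uniformly in $\rho\ge2R$.
\end{lemma}

\begin{proof}
Let $w=e^ru_j(i)$ and $v=r^{m/2}w$. On radial functions $(-\Delta+1)^{-1}$ has the kernel $(rr')^{-\mu}I_\mu(r_<)K_\mu(r_>)$ with respect to $r'^mdr'$, where $\mu=n/2-1$. For $r,r'\ge1$ this kernel is at most $C(rr')^{-m/2}e^{-|r-r'|}$. Hence \eqref{dia} gives
\begin{equation}\label{vb}
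|v|\le C\min\big(1,e^{2(r-R)}\big)\qquad(r\ge1),
\end{equation}
with $C$ independent of $R$. Consequently $Q_i(f_j)\le C$, and $\|Dw\|\le C$ by Lemma \ref{lem-agmon}.

Let $\chi(r)$ be the continuous function which equals $1$ on $[R/2,\rho]$, vanishes outside $[R/4,2\rho]$, and is linear on the two remaining intervals. Put $\zeta=\chi\,q\,g_l$ and $z=r^{-m/2}\zeta$. We test the equation $(H+1)u_j(i)=f_j$ with $e^rz$ and integrate by parts in $r$:
\begin{align*}
\langle e^rz,f_j\rangle&=\langle Dz,Dw\rangle+\int\big(\bar z\,D_rw-\overline{D_rz}\,w\big)\,dx\\
&=\langle Dz,Dw\rangle-2\iint\overline{D_r\zeta}\;v\,d\omega\,dr.
\end{align*}
By Lemma \ref{lem-q} the left hand side tends to $\delta_{lj}$, and
\[
\|Dz\|^2\le C\int_{R/4}^\infty\!\int_\Sp(|Dq|^2+r^{-2})\,d\omega\,dr\to0.
\]
Now $D_r\zeta=\chi'qg_l+\chi g_lD_rq$. By \eqref{vb} and Lemma \ref{lem-q}, the contribution of the second summand tends to zero, and so does that of the first one on $[R/4,R/2]$. What remains is exactly $a^\rho_{lj}(i)$.
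\end{proof}

\section{\bf A magnetic mirror}\label{sec-mirror}

\subsection{Approximate solutions and the spectral density}
Let $A\in C_0^\infty$ and $H=H_A$. By Lemma \ref{lem-scat}, the formula
\[
[f]_k^2=\frac{2k}{\pi}\,\im\big\langle f,(H-k^2-i0)^{-1}f\big\rangle,\qquad k>0,
\]
defines a continuous seminorm on the $L^2$ functions supported in any given ball. The measure $[f]_k^2\,dk$ is the spectral measure of $f$ for $\sqrt H$. Thus
\begin{equation}\label{semi}
\int_0^\infty[f]_k^2\,dk=\|f\|^2,\qquad[(H-k^2)u]_k=0\quad\text{for } u\in C_0^\infty.
\end{equation}
Fix a compact interval $I\subset(0,\infty)$. For a family $f=(f_k)_{k\in I}$ supported in a fixed ball we write
\[
N(f)=\Big(\int_I[f_k]_k^2\,dk\Big)^{1/2},\qquad\|f\|_I=\sup_{k\in I}\big(\|f_k\|+\|\pd_kf_k\|\big).
\]
The seminorm $N$ does not change if $f_k$ is multiplied by a scalar phase depending on $k$. The next lemma allows us to estimate $N$ without knowing anything about $H$.

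\begin{lemma}\label{lem-slab}
Let $t(x)$ and $\Theta_k(t)$ be real functions with $|\pd_t\pd_k\Theta|\le2$. Then
\[
N\big(e^{i\Theta_k(t(x))}f_k\big)\le C\sum_{j\in\Z}\|\one_{\{j\le t<j+1\}}\,f\|_I,
\]
where $C$ depends only on $I$.
\end{lemma}

\begin{proof}
Fix $k_0\in I$. We have $[f_k]_k\le[f_{k_0}]_k+\int_I[\pd_{k'}f_{k'}]_k\,dk'$. So \eqref{semi} and Minkowski's inequality give $N(f)\le C\|f\|_I$. Apply this on each slab $\{j\le t<j+1\}$, after dividing by the scalar phase $e^{i\Theta_k(j)}$.
\end{proof}

Fix $\sigma\in C^\infty(\R)$ with $\sigma=0$ on $(-\infty,0]$ and $\sigma=1$ on $[1,\infty)$, and let $\sigma_\nu(x)=\sigma(r-\nu)$. For $Y\in C^\infty(\Sp)$ we introduce the sources of the outgoing and incoming waves with profile $Y$,
\[
J^\pm_kY=[-\Delta,\sigma_\nu]\big(r^{-m/2}e^{\pm ikr}Y\big)=-r^{-m/2}e^{\pm ikr}\big(\sigma''\pm2ik\sigma'\big)(r-\nu)\,Y(\omega).
\]
By Lemma \ref{lem-slab},
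\begin{equation}\label{Jb}
N(J^\pm Y)\le C\|Y\|_{L^2(\Sp)}.
\end{equation}
The following result says that an outgoing wave comes back with the same profile and with a phase which does not depend on the profile.

\begin{proposition}\label{prop-mirror}
Let $2n/3<p<\infty$ and $\delta>0$. There exist numbers $\nu,\ell>1/\delta$, a real one-form $A_1\in C_0^\infty(\{r>\nu+1\})$ and a real function $\phi\in C^1(I)$ such that
\[
\|dA_1\|_p+\|dA_1\|_\infty\le\delta,\qquad\ell/2\le\phi'\le2\ell,
\]
and such that for every $A_0\in C_0^\infty(\{r<\nu\})$ the operator $H=H_{A_0+A_1}$ satisfies
\begin{equation}\label{mirror}
N\big(J^+Y+e^{i\phi}J^-Y\big)\le\delta\,\|Y\|_{C^2(\Sp)}\qquad\forall\,Y\in C^\infty(\Sp).
\end{equation}
\end{proposition}

The proof occupies the rest of this section. We may assume $\|Y\|_{C^2}\le1$. Since $p>2n/3\ge(n+2)/3$, we can fix $\gamma$ with
\begin{equation}\label{gamma}
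\frac14<\gamma<\frac13,\qquad p\Big(4\gamma-\frac13\Big)>1+\frac m3.
\end{equation}
The construction has five parameters, which are chosen in this order: $\lambda$ large, $T$ large, $\eps$ small, $\nu$ large, $R$ large. We call a quantity \emph{negligible} if it tends to zero, uniformly in $Y$ and $A_0$, when we take the upper limits $R\to\infty$, $\nu\to\infty$, $\eps\to0$, $T\to\infty$, $\lambda\to\infty$ successively. Subscripts indicate the parameters on which a constant depends.

\subsection{The entrance}\label{ss-entrance}
Here a slowly growing periodic potential collects the outgoing wave at its maxima and the incoming wave at its minima.

Let $Q=[-\frac12,\frac12]^m$ and $y_\pm=\pm e_1/4$. Choose an odd function $\alpha\in C^\infty(\T^m)$ which attains its maximum only at $y_+$ and equals $1-\frac12|y-y_+|^2$ near this point. For $\mu\in\R$ consider
\[
\LL_\mu=-\Delta_y-2\mu\alpha\qquad\text{in } L^2(\T^m).
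\]
Its lowest eigenvalue $e(\mu)$ is simple. The normalized positive eigenfunction $\psi_\mu(y)$ is smooth in $(\mu,y)$. We have $\psi_0=1$, $e(0)=0$, $\psi_{-\mu}(y)=\psi_\mu(-y)$ and $e(-\mu)=e(\mu)$. Let
\[
G_\mu(y)=(\sqrt\mu/\pi)^{m/4}e^{-\sqrt\mu\,|y|^2/2},\qquad\text{so that}\qquad(-\Delta+\mu|y|^2)G_\mu=m\sqrt\mu\,G_\mu.
\]

\begin{lemma}\label{lem-harm}
As $\lambda\to\infty$, the families $\psi_{\pm k\lambda}-G_{k\lambda}(\cdot-y_\pm)$ tend to zero in $C^1(I;L^2(Q))$.
\end{lemma}

\begin{proof}
By symmetry it suffices to take the upper sign. By the harmonic approximation \cite{s2}, the two lowest eigenvalues of $\LL_\mu+2\mu$ are asymptotic to $m\sqrt\mu$ and $(m+2)\sqrt\mu$ as $\mu\to\infty$. The function $G_\mu(\cdot-y_+)$, cut off near $y_+$, is a non-negative quasimode for $m\sqrt\mu$ with error $\mathcal O(\mu^{-\infty})$. Hence $\psi_\mu-G_\mu(\cdot-y_+)=\mathcal O(\mu^{-\infty})$ in $L^2(Q)$.

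The second $\mu$-derivative of this difference stays bounded, because $\alpha$ is bounded and the spectral gap is eventually at least $1$. By interpolation the first derivative is $\mathcal O(\mu^{-\infty})$ as well.
\end{proof}

Fix $\beta\in C^\infty(\R)$ with $\beta=1$ on $(-\infty,\frac13]$ and $\beta=0$ on $[\frac23,\infty)$. For $k\in I\cup(-I)$ put $\mu=\mu_k(\tau)=k\lambda\beta(\tau/T)$ and
\[
\vartheta_k(\tau)=\frac1{2k}\int_T^\tau e(\mu_k(\tau'))\,d\tau',\qquad V_k(\tau,y)=\psi_\mu-2ik\,(\LL_\mu-e(\mu))^{-1}\pd_\tau\psi_\mu.
\]
This is well defined since $\pd_\tau\psi_\mu\perp\psi_\mu$. We have
\begin{equation}\label{adiab}
e^{-i\vartheta_k}(2ik\pd_\tau+\LL_\mu)(e^{i\vartheta_k}V_k)=2ik\,\pd_\tau(V_k-\psi_\mu)=\mathcal O_\lambda(T^{-2}),
\end{equation}
and the same bound holds for the $k$-derivative. Note that $\vartheta_{-k}=-\vartheta_k$. Moreover $V_k=1$ and $\vartheta_k=0$ for $\tau\ge T$, while $V_k=\psi_{k\lambda}$ for $\tau\le2$.

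Cover $\Sp$, up to a null set, by finitely many disjoint open sets $U_i$ of diameter less than $\eps$. On each of them let $\Phi$ denote normal coordinates centered at a point of $U_i$. Choose $\chi,\tilde\chi\in C_0^\infty(\bigcup U_i)$ with values in $[0,1]$, such that $\|1-\chi\|_{L^2}\le\eps$ and $\tilde\chi=1$ near $\supp\chi$. With $g=\chi Y$ and $\tau=\nu^2/r$ we define, for $\nu\le r\le\nu^2+1$ and $k\in I$,
\begin{align*}
\Ae&=a\,dr,\qquad a=\nu^2r^{-2}\lambda\,\beta(\tau/T)\,\tilde\chi(\omega)\,\alpha(\nu\Phi(\omega)),\\
u^\pm_k&=r^{-m/2}e^{\pm i(kr+\vartheta_k(\tau))}\,g(\omega)\,V_{\pm k}(\tau,\nu\Phi(\omega)).
\end{align*}
The form $\Ae$ vanishes for $r\le\nu^2/T$. As $dr\wedge dr=0$, only angular derivatives of $a$ enter its field. Thus
\begin{equation}\label{cost-e}
|d\Ae|\le C_{\lambda,T,\eps}\,\nu^{-3},\qquad\|d\Ae\|_p^p\le C_{\lambda,T,\eps}\,\nu^{2n-3p}.
\end{equation}

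For any real $k$ we have
\begin{multline*}
r^{m/2}e^{-ikr}(H_{\Ae}-k^2)\big(r^{-m/2}e^{ikr}v\big)\\
=-2ik\,\pd_rv-2ka\,v-r^{-2}\Delta_\Sp v+\Big\{-(\pd_r-ia)^2+\frac{m(m-2)}{4r^2}\Big\}v.
\end{multline*}
Here $\pd_r=-\nu^2r^{-2}\pd_\tau$. In the coordinates $\Phi$, the operator $\Delta_\Sp$ differs from the flat Laplacian by second order terms with coefficients $\mathcal O(\eps)$ and by first order terms with bounded coefficients. So in the variable $y=\nu\Phi$ the leading part of the right hand side is $\nu^2r^{-2}(2ik\pd_\tau+\LL_\mu)v$.

By \eqref{adiab}, the function $r^{m/2}e^{\mp i(kr+\vartheta_k)}(H_{\Ae}-k^2)u_k^\pm$ and its $k$-derivative are bounded by
\[
\frac{\nu^2}{r^2}\big(C_\lambda T^{-2}+C_{\lambda,T}\,\eps+C_{\lambda,T,\eps}\,\nu^{-1}\big)\qquad\text{for }\ \nu^2/T\le r\le\nu^2+1,
\]
and by $C_\eps r^{-2}$ for $\nu\le r\le\nu^2/T$. The integral of $\nu^2r^{-2}$ over the first range is at most $T$. Lemma \ref{lem-slab} with $t=r$ now shows that
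\begin{equation}\label{err-e}
N\big(\sigma_\nu(1-\sigma_{\nu^2})(H_{\Ae}-k^2)u^\pm_k\big)\quad\text{is negligible.}
\end{equation}

\subsection{The loops}
Next we join each maximum to a neighboring minimum by a long one-way waveguide. All the guides will be congruent, so that they produce exactly the same phase.

A \emph{cell} is a set $c=\Phi^{-1}((j+Q)/\nu)$, $j\in\Z^m$, in the chart of some $U_i$, which meets $U_i\cap\supp\chi$. For large $\nu$ the cells lie in the respective $U_i$, they cover $\supp\chi$ without overlapping, and there are at most $C\nu^m$ of them. On $c$ we use the variable $y=\nu\Phi-j\in Q$, and we denote by $\omega_c$ the point $y=0$. Consider the geodesic through $\omega_c$ tangent to the first coordinate line. Let $\omega_c^\pm$ be its points at signed distance $\pm1/(4\nu)$ from $\omega_c$. Then
\begin{equation}\label{dist}
\nu\,{\rm dist}(\omega,\omega_c^\pm)=|y-y_\pm|+\mathcal O(\eps)\qquad\text{on } c,
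\end{equation}
and $c$ contains the $1/(10\nu)$-neighborhood of the arc joining $\omega_c^+$ to $\omega_c^-$.

In a closed plane sector of opening $1/(2\nu)$ fix a smooth embedded curve contained in $\{r\ge1\}$. We require that it starts with the segment $1\le r\le2$ of one side and ends with the same segment of the other side. Dilate it by $R$ and prolong it along the two sides to the vertex. Parametrize the resulting curve $\Gamma$ by arc length $s\in[0,\ell]$, and let $t=\min(s,\ell-s)$. Here $\ell/R\ge4$ depends only on $\nu$. The curvature $\kappa$ of $\Gamma$ vanishes for $t\le2R$, and $|\kappa^{(j)}|\le C_{\nu,j}R^{-1-j}$. For each cell $c$ we take the congruent copy of $\Gamma$ which leaves the origin along $\omega_c^+$ and returns along $\omega_c^-$.

Fix a smooth non-decreasing function $\upsilon$ with $\upsilon(t)\le t$, which equals $t$ for $t\le\frac12$ and is constant for $t\ge1$. Put
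\[
\xi(s)=\nu^{-2}R\,\upsilon(t/R),\qquad w(s)=\nu\lambda^{-1/4}\xi^\gamma,\qquad\varrho(s)=\frac{\nu}{20}\,\xi^{1/3}.
\]
These functions are constant for $t\ge R$, and $\xi$ is comparable with $t/\nu^2$ for $t\le2R$. The beam will have width $w$ and the guide will have radius $\varrho$.

Let $z\in\R^m$ be normal coordinates along $\Gamma$, with $z_1$ in the plane of the curve. The metric is $h^2ds^2+dz^2$, where $h=1-\kappa z_1$. For large $R$ the tube $\{t>\nu^2-1,\ |z|<\varrho\}$ is embedded and lies in the cone over the interior of its cell. Indeed, $\varrho/t\le1/(15\nu)$ on the straight parts, and $\varrho=o(R)$ on the rest. In particular the tubes are disjoint.

Let $\zeta$ be smooth, equal to $1$ on $[0,\frac12]$ and supported in $[0,1)$. In each tube we set
\[
\Ag=a\,ds,\qquad a=-\frac{|z|^2}{2w^4}\,\zeta(|z|/\varrho),
\]
and we set $\Ag=0$ elsewhere. Then
\[
|d\Ag|\le C\varrho\,w^{-4}\le C_\lambda\nu^{-3}\xi^{1/3-4\gamma}\le C_\lambda\nu^{-3}.
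\]
We sum over the tubes, treating $t\le2R$ and $t>2R$ separately. In view of \eqref{gamma},
\begin{align}
\|d\Ag\|_p^p&\le C_\lambda\,\nu^{2m-3p}\int\xi^{m/3-p(4\gamma-1/3)}\,ds\nonumber\\
&\le C_\lambda\,\nu^{2n-3p}+C_{\lambda,\nu}\,R^{1+m/3-p(4\gamma-1/3)},\label{cost-g}
\end{align}
which is negligible.

The beam in a tube is defined by
\begin{gather*}
b_k=e^{i(ks+\theta_k(s))}\,\zeta(2|z|/\varrho)\,F_k,\qquad
F_k=w^{-m/2}\,G_k\Big(\frac{z-z_0}{w}\Big)\exp\Big(\frac{ikw'|z|^2}{2w}\Big),\\
z_0=-k\kappa w^4e_1,\qquad\theta_k(s)=-\frac1{2k}\int_{\nu^2}^s\big(m\sqrt k\,w^{-2}-k^3\kappa^2w^4\big)\,ds'.
\end{gather*}
On its support $e^{-iks}(H_{\Ag}-k^2)e^{iks}=P+P'$, where
\begin{align*}
P&=-2ik\,\pd_s-\Delta_z+k\,w^{-4}|z|^2+2k^2\kappa z_1,\\
P'&=-h^{-2}(\pd_s-ia)^2-2ik(h^{-2}-1)(\pd_s-ia)+k^2(h^{-2}-1-2\kappa z_1)\\
&\quad-\kappa'z_1h^{-3}(\pd_s+ik-ia)+\kappa h^{-1}\pd_{z_1}.
\end{align*}
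The potential in $P$ equals $kw^{-4}|z-z_0|^2-k^3\kappa^2w^4$. Since $w$ is constant wherever $\kappa\ne0$, a direct computation gives
\begin{equation}\label{beam}
e^{-i\theta_k}P(e^{i\theta_k}F_k)=k^2\,\frac{w''}{w}\,|z|^2F_k+2ik\,z_0'\cdot\nabla_zF_k.
\end{equation}

For $t\le R$ we have $|w^{(j)}|\le Cw\,t^{-j}$ and $w^2\le Ct$. For large $R$ we have $|\kappa^{(j)}|\le w^{-3-2j}$ for $j\le2$, because $\gamma<1/3$. Consequently, up to polynomials in $z/w$, each $s$-derivative of $e^{-iks}b_k$ produces a factor $\mathcal O(w^{-2})$, and each $z$-derivative a factor $\mathcal O(w^{-1})$. Every term of $P'$ therefore contributes $\mathcal O(w^{-4})$ in $L^2(dz)$. The commutator of $P$ with the cutoff contributes $\mathcal O(w^{-2}(w/\varrho)^j)$ for any fixed $j$, by Gaussian decay.

Together with \eqref{beam}, this shows that $e^{-i(ks+\theta_k)}(H_{\Ag}-k^2)b_k$ and its $k$-derivative are bounded in $L^2(dz)$ by
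\[
C\,\frac{w^2}{t^2}\,\one_{\{t\le R\}}+C_\nu\frac{w^3}{R^2}\,\one_{\{t\ge2R\}}+\frac{C}{w^4}+\frac{C_j}{w^2}\Big(\frac w\varrho\Big)^j.
\]
We sum the suprema of this expression over the unit intervals in $s$. If $j$ is large, the range $t\le2R$ contributes at most
\[
C\int_{1/2}^\infty\Big(\lambda^{-1/2}\xi^{2\gamma-2}+\lambda\nu^{-2}\xi^{-4\gamma}+\lambda^{1/2-j/4}\xi^{-j(1/3-\gamma)}\Big)\,d\xi\le C\big(\lambda^{-1/2}+\lambda\nu^{-2}\big).
\]
The range $t>2R$ contributes at most $C_{\lambda,\nu}(R^{3\gamma-1}+R^{1-4\gamma})$. Both quantities are negligible.

Let $b_{k,c}$ be the beam in the tube of the cell $c$, and put
\[
\ug_k=e^{i\vartheta_k(1)}\sum_c\nu^{-m/2}g(\omega_c)\,b_{k,c}.
\]
The beams have disjoint supports and the common phase $ks+\theta_k(s)$. Moreover $\sum_c\nu^{-m}|g(\omega_c)|^2\le C$. So Lemma \ref{lem-slab}, applied with the coordinate $s$, shows that
\begin{equation}\label{err-g}
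N\big(\sigma_{\nu^2}(H_{\Ag}-k^2)\ug_k\big)\quad\text{is negligible.}
\end{equation}

\subsection{Proof of Proposition \ref{prop-mirror}}
We glue the two constructions in the shell $\Omega=\{\nu^2<r<\nu^2+1\}$. With $\Sigma=\sigma_{\nu^2}$ define
\begin{gather*}
A_1=(1-\Sigma)\Ae+\Sigma\Ag,\qquad\phi(k)=k\ell+\theta_k(\ell-\nu^2)+2\vartheta_k(1),\\
u_k=(1-\Sigma)(u_k^++e^{i\phi}u_k^-)+\Sigma\,\ug_k.
\end{gather*}
Then $A_1\in C_0^\infty(\{r>\nu+1\})$. Also $\phi'=\ell+\mathcal O_{\lambda,T,\nu}(R^{1-2\gamma})$, so that $\ell/2\le\phi'\le2\ell$ for large $R$.

The gluing adds the term $d\Sigma\wedge\Ag$ to the field. On $\Omega$ we have $\Ag=\mathcal O_\lambda(\nu^{-2})$, and $|dr\wedge ds|=|z|/r\le C/\nu$ in the tubes. Thus this term is $\mathcal O_\lambda(\nu^{-3})$. By \eqref{cost-e} and \eqref{cost-g}, $\|dA_1\|_p+\|dA_1\|_\infty$ is negligible.

For $r\ge\nu$ we have
\begin{align}
(H-k^2)u_k&=(1-\Sigma)(H-k^2)(u_k^++e^{i\phi}u_k^-)+\Sigma(H-k^2)\ug_k\nonumber\\
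&\quad+[H,\Sigma]\big(\ug_k-u_k^+-e^{i\phi}u_k^-\big).\label{glue}
\end{align}
On $\Omega$ we split $\ug=u^{{\rm g},+}+u^{{\rm g},-}$ into the parts carried by the initial and by the final ends of the tubes, and we estimate these parts separately. The forms $\Ae$, $\Ag$, $A_1$ and their divergences are $\mathcal O_{\lambda,T}(\nu^{-2})$ on $\Omega$. Hence, up to a negligible error in $N$, we may replace $H$ by $H_{\Ae}$ in the first term of \eqref{glue} and by $H_{\Ag}$ in the second. These two terms are then negligible by \eqref{err-e} and \eqref{err-g}.

For the last term consider on $\Omega$ the functions
\[
Z^+=e^{-i(kr+\vartheta_k(1))}\big(u^{{\rm g},+}_k-u_k^+\big),\qquad Z^-=e^{i(kr+\vartheta_k(1))}\big(e^{-i\phi}u^{{\rm g},-}_k-u_k^-\big).
\]
They vanish outside the cones over the cells. At the two ends of a tube we have
\[
\frac{|z|}\nu=|y-y_\pm|+\mathcal O(\eps),\quad r-t=\frac{|z|^2}{2\nu^2}+\mathcal O(\nu^{-2}),\quad\frac{w'}w=\pm\frac\gamma t,
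\]
where we used \eqref{dist}. In addition $\kappa=0$, $w=\nu\lambda^{-1/4}(1+\mathcal O(\nu^{-2}))$ and $V_{\pm k}=\psi_{\pm k\lambda}$ there. By the choice of $\phi$, it follows that over the cell $c$
\begin{multline*}
\nu^mZ^\pm=g(\omega_c)\Big[\zeta(40|y-y_\pm|)\,G_{k\lambda}(y-y_\pm)\,e^{\pm ik(\gamma-1)|y-y_\pm|^2/2}-\psi_{\pm k\lambda}(y)\Big]\\
+\mathcal O_\lambda(\eps)+\mathcal O_{\lambda,T,\eps}(\nu^{-1}),
\end{multline*}
and $\nu^m\pd_rZ^\pm=\mathcal O_{\lambda,T}(\nu^{-2})$. These relations may be differentiated once in $k$.

The Gaussian $G_{k\lambda}$ concentrates on the scale $\lambda^{-1/4}$. So by Lemma \ref{lem-harm} the square bracket tends to zero in $C^1(I;L^2(Q))$ as $\lambda\to\infty$. The volume element is comparable with $\nu^m\,dr\,dy$, and there are at most $C\nu^m$ cells. Hence $\|Z^\pm\|_I+\|\pd_rZ^\pm\|_I$ is negligible. By Lemma \ref{lem-slab}, so is the last term of \eqref{glue} in the seminorm $N$.

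We have shown that $N(\sigma_\nu(H-k^2)u_k)$ is negligible. Now $\sigma_\nu u_k\in C_0^\infty$, and $u_k=r^{-m/2}(e^{ikr}+e^{i\phi}e^{-ikr})g$ for $\nu\le r\le\nu+1$. Therefore
\[
(H-k^2)(\sigma_\nu u_k)=J_k^+g+e^{i\phi}J_k^-g+\sigma_\nu(H-k^2)u_k.
\]
By \eqref{semi}, $N(J^+g+e^{i\phi}J^-g)$ is negligible. Since $\|g-Y\|_{L^2}\le\eps$, estimate \eqref{Jb} allows us to replace $g$ by $Y$. A successive choice of the five parameters completes the proof. \qed

\section{\bf Proofs of the main results}\label{sec-proofs}

\subsection{Proof of Theorem \ref{thm-1}}
Fix $M$. By Lemma \ref{lem-lower} we can choose $R$ such that the matrices \eqref{amp} satisfy $|\det a^\rho(i)|\ge1/2$ for all $\rho\ge2R$. They are holomorphic in the upper half-plane. For $c\in\C^M$ put $f_c=\sum c_jf_j$. The Cauchy-Schwarz inequality and \eqref{agmon} give
\begin{equation}\label{aQ}
|a^\rho(k)\,c|^2\le4Me^2\,|k|^{-2}\,Q_k(f_c),\qquad\rho\ge\max(2R,1/k_2).
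\end{equation}
By Montel's theorem, $a^\rho$ converges along a sequence $\rho\to\infty$ to a holomorphic matrix function $a$. It satisfies \eqref{aQ}, and $\det a(i)\ne0$.

Let $\mathcal W(E)$ be the density of the absolutely continuous part of the matrix spectral measure of $f_1,\dots,f_M$. By Fatou's theorem, for almost every $E>0$ and all $c$, the function $\langle f_c,(H-k^2)^{-1}f_c\rangle$ has a finite limit as $k\to\sqrt E$ non-tangentially. The imaginary part of this limit is $\pi\langle c,\mathcal W(E)c\rangle$.

With $u=(H-k^2)^{-1}f_c$ we have $2k_1k_2\|u\|^2=\im\langle f_c,u\rangle$, so $k_2\|u\|\to0$. As $f_c$ has compact support, the weight $e^{2k_2r}$ in $Q_k$ can be dropped in the limit, and
\[
Q_k(f_c)\to\pi\sqrt E\,\langle c,\mathcal W(E)c\rangle.
\]
If $\mathcal W(E)c=0$ for some $c\ne0$, then by \eqref{aQ} the matrix $a(k)$ stays bounded and $a(k)c\to0$. Hence $\det a(k)\to0$. By Lemma \ref{lem-priv} this can happen only for $E$ in a null set.

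So $\mathcal W(E)$ has rank $M$ for almost every $E>0$. Since $M$ is arbitrary and $H\ge0$, the theorem follows. \qed

\subsection{Proof of Theorem \ref{thm-2}}
We first show that one mirror pushes almost all of the spectral measure of a given vector into a set of small length.

\begin{lemma}\label{lem-dense}
Let $A_0,f\in C_0^\infty$, let $I\subset(0,\infty)$ be a compact interval, and let $\epsilon>0$. Let $A_1$ be given by Proposition \ref{prop-mirror} with a sufficiently small $\delta$, and let $H=H_{A_0+A_1}$. Then there is a compact set $I'\subset I$ such that
\[
|I\setminus I'|<\epsilon,\qquad\int_{I'}[f]_k^2\,dk<\epsilon.
\]
\end{lemma}

\begin{proof}
Let $S(k)=S_0+\mathcal K(k)$ and $\mathcal F_k$ be the scattering data of $A_0$ and $f$ from Lemma \ref{lem-scat}. The essential spectrum of the unitary operator $S(k)$ is $\{\pm i^{-m}\}$, so its spectrum is countable. Hence the pairs $(k,e^{i\phi})$ with $k\in I$ and $e^{-i\phi}\in\sigma(S(k))$ form a compact null set. Cover it by finitely many open rectangles of total area less than $\epsilon/2$. Let $\mathcal G$ be the compact complement of their union. It does not depend on $\delta$.

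For $(k,e^{i\phi})\in\mathcal G$ put $g=(1-e^{i\phi}S(k))^{-1}\mathcal F_k$. These functions are bounded in $L^2(\Sp)$. They are even bounded in $C^\infty(\Sp)$, because
\[
g=\frac{1+e^{i\phi}S_0}{1-(-1)^me^{2i\phi}}\,\big(\mathcal F_k+e^{i\phi}\mathcal K(k)g\big),
\]
and the denominator does not vanish on $\mathcal G$. Lemma \ref{lem-scat} with $Y=e^{i\phi}g$ now gives solutions of $(H_{A_0}-k^2)u=f$ with
\begin{equation}\label{standing}
u=r^{-m/2}\big((e^{ikr}+e^{i\phi}e^{-ikr})\,g+\mathcal O(1/r)\big).
\end{equation}
The remainder bound holds for all derivatives in $r$ and $\omega$, uniformly on $\mathcal G$.

Let $\nu,\ell$ and $\phi(k)$ be as in Proposition \ref{prop-mirror}, and let
\[
I'=\{k\in I:(k,e^{i\phi(k)})\in\mathcal G\}.
\]
Since $\ell/2\le\phi'\le2\ell$, a rectangle with side lengths $d_1$ in $k$ and $d_2$ in $\phi$ removes from $I$ a set of measure at most $d_1d_2+4d_2/\ell$. Thus $|I\setminus I'|<\epsilon$ for small $\delta$.

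Take $k\in I'$ and the solution \eqref{standing} with $\phi=\phi(k)$. For small $\delta$ the supports of $A_0$ and $f$ lie in $\{r<\nu\}$, and then
\[
f=(H-k^2)\big((1-\sigma_\nu)u\big)+J_k^+g+e^{i\phi}J_k^-g+\nu^{-1}r^{-m/2}\,\Xi_k(r-\nu,\omega).
\]
Here $\Xi_k$ is supported in $[0,1]\times\Sp$, and all its derivatives are bounded uniformly in $k$ and $\delta$.

We expand $g$ in the eigenfunctions $Y_j$ of the Laplacian on $\Sp$, and $\Xi_k$ in those of the Laplacian on $\T\times\Sp$. The latter, multiplied by $r^{-m/2}$, give orthonormal functions $\mathsf e_j\in L^2(\R^n)$ supported in $\{\nu\le r\le\nu+1\}$. In both expansions the coefficients decay faster than any power of $j$, uniformly in $k$ and $\delta$. By \eqref{semi},
\[
[f]_k\le C\sum_{j\ge1}j^{-2}\bigg(\frac{[J_k^+Y_j+e^{i\phi}J_k^-Y_j]_k}{\|Y_j\|_{C^2}}+\frac{[\mathsf e_j]_k}{\nu}\bigg),\qquad k\in I',
\]
with $C$ independent of $\delta$. In view of \eqref{mirror} and \eqref{semi}, the norm of the right hand side in $L^2(I)$ is at most $C(\delta+1/\nu)\le2C\delta$.
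\end{proof}

For $f\in C_0^\infty$ and $B\in X$ let $\mu_{B,f}$ be the spectral measure of $f$ for $\sqrt{H(B)}$. It depends weakly continuously on $B$. Let $\mathcal U(f,I,\epsilon)$ be the set of those $B\in X$ for which there is a compact $I'\subset I$ with $|I\setminus I'|<\epsilon$ and $\mu_{B,f}(I')<\epsilon$. This set is open, since the measure of a closed set is upper semicontinuous under weak convergence.

It is also dense. By Remark \ref{rem-basic} and the definition of $X_*$, it suffices to approximate $B_0=dA_0$ with $A_0\in C_0^\infty$. Write $A(B_0)=A_0+d\varphi_0$, where $\varphi_0$ is smooth, and apply Lemma \ref{lem-dense} to $A_0$ and $e^{-i\varphi_0}f$. Both $A_1$ and $A(dA_1)$ vanish on $\{r<\nu\}$. So they differ by $d\varphi_1$, with $\varphi_1=0$ on $\supp f$. By gauge invariance
\[
B_0+dA_1\in\mathcal U(f,I,\epsilon).
\]
The field $dA_1$ is arbitrarily small in $L^p\cap L^\infty$, for any prescribed $p>2n/3$, and it is supported arbitrarily far away. Hence it is arbitrarily small in $X$.

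Suppose that $B\in\mathcal U(f,I,2^{-j})$ for all $j$, and let $I_j'$ be the corresponding sets. Then $\liminf I_j'$ has full Lebesgue measure in $I$ and has $\mu_{B,f}$-measure zero. So $\mu_{B,f}$ is singular on $I$.

To exclude eigenvalues, consider the set $\mathcal V(f,\epsilon)$ of those $B$ for which $\mu_{B,f}\otimes\mu_{B,f}$ gives the diagonal a mass less than $\epsilon$. It is open for the same reason as above. By Lemma \ref{lem-scat} it contains all $dA_0$ with $A_0\in C_0^\infty$, so it is dense.

We intersect the sets $\mathcal U(f,[1/l,l],2^{-j})$ and $\mathcal V(f,2^{-j})$ over the integers $j,l\ge2$ and over a countable family of $f\in C_0^\infty$ which is dense in $L^2$. By Baire's theorem this is a dense $G_\delta$ set. For its elements all the measures $\mu_{B,f}$ are singular and have no atoms. The spectrum equals $[0,\infty)$ by Remark \ref{rem-basic}. \qed

\subsection{Proof of Corollary \ref{cor}}
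(i) The vectors $u$ whose spectral measure has a bounded, compactly supported density are dense in the absolutely continuous subspace. For such $u$ and $v=e^Hu$, Plancherel's theorem gives
\[
\int_\R|\langle f,e^{-itH}v\rangle|^2\,dt\le C_u\|f\|^2\qquad\forall\,f\in L^2.
\]
Since $\one_\Omega e^{-H}$ is Hilbert-Schmidt by \eqref{dia}, the claim follows by summing over its singular vectors.

(ii) Suppose that the integral is finite. Then for every $f$ the joint spectral measure of $Wf$ and $u$ has a square integrable Fourier transform. It is thus both absolutely continuous and singular, and so it vanishes. This gives $\langle Wf,u\rangle=0$ for all $f$, and hence $u=0$.

For the last assertion, note that the norm in question is even in $t$, by duality. Then take $u=\chi(H)Wf$ with $f$ such that $u\neq0$. \qed

\appendix
\section{}

\noindent We state here two classical results which were used above. The first one is the uniqueness theorem of Lusin and Privalov, see \cite[Chap.~III]{koo}.

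\begin{lemma}\label{lem-priv}
A function which is holomorphic in the upper half-plane, and has non-tangential limit zero on a subset of $\R$ of positive measure, vanishes identically.
\end{lemma}

\noindent The second one summarizes stationary scattering theory for smooth compactly supported perturbations, see \cite{me,ya}.

\begin{lemma}\label{lem-scat}
Let $A\in C_0^\infty(\R^n)$ be real. Then $H_A$ is purely absolutely continuous. The limit $(H_A-k^2-i0)^{-1}:L^2_{\rm comp}\to L^2_{\rm loc}$ exists and is continuous in $k>0$. For $f\in C_0^\infty(\R^n)$ and $Y\in C^\infty(\Sp)$ the equation $(H_A-k^2)u=f$ has a smooth solution of the form
\[
u=r^{-m/2}\Big(e^{-ikr}Y+e^{ikr}\big(S(k)Y+\mathcal F_k\big)+\mathcal O(1/r)\Big),\qquad r\to\infty.
\]
The remainder bound holds for all derivatives in $r$ and $\omega$, uniformly for $k$ in compact subsets of $(0,\infty)$ and $Y$ in bounded subsets of $C^\infty(\Sp)$. The operator $S(k)$ is unitary in $L^2(\Sp)$, and
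\[
S(k)=S_0+\mathcal K(k),\qquad(S_0Y)(\omega)=i^{-m}\,Y(-\omega).
\]
The integral kernel of $\mathcal K(k)$ and the function $\mathcal F_k$ do not depend on $Y$. They are smooth, and continuous in $k$ in the $C^\infty$ topology.
\end{lemma}

\noindent The solution is $u=u_0+(H_A-k^2-i0)^{-1}\big(f-(H_A+\Delta)u_0\big)$, where $u_0$ is the superposition of plane waves with incoming profile $Y$. The expansion follows from the method of stationary phase and the asymptotics of the Hankel functions.

\end{document}
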